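\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ln}[1]{\|#1\|_{L^2_{\mathrm{ul}}}}
\newcommand{\Hn}[1]{\|#1\|_{H^1_{\mathrm{ul}}}}

\begin{document}

\title[Decay of homogeneous turbulence]{Decay of homogeneous turbulence in 1D viscous compressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of the 1D isentropic compressible Navier--Stokes equations for spatially homogeneous random initial data. The data are bounded, have a finite range of dependence and small mean energy, and do not decay at infinity. We prove that the mean energy satisfies $t^{2/3}E(t)\to C_*$, with an explicit constant that is independent of the viscosity. On the length scale $t^{2/3}$, the flow converges in law to two independent solutions of the inviscid Burgers equation with white noise data. Both results follow from a pointwise comparison with two Burgers flows. The proof combines a decoupling estimate valid at large Reynolds numbers with a multiscale analysis of the rare regions where that estimate does not apply.
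\end{abstract}

\maketitle

\section{Introduction}
In the Lagrangian mass coordinate $x$, the specific volume $v$ and the velocity $u$ of a viscous isentropic gas on the line obey
\begin{equation}\label{eq:NS}
\begin{dcases}
v_t-u_x=0, & x\in\R,\ t>0,\\
u_t+p(v)_x=\nu(u_x/v)_x, & x\in\R,\ t>0,\\
v(x,0)=v_0(x),\ u(x,0)=u_0(x), & x\in\R.
\end{dcases}
\end{equation}
We take $p(v)=v^{-\gamma}$ with $\gamma>1$, and $\nu>0$ is fixed. Write $U=(v-1,u)$, $c=\sqrt\gamma$, $\lambda_1=c$ and $\lambda_2=-c$. The amplitudes of the right- and left-going sound waves are
\begin{equation}\label{eq:ui}
u_i=\frac{\gamma+1}{4}\,[u-\lambda_i(v-1)]\qquad(i=1,2).
\end{equation}
Our aim is to find the long-time asymptotics of~\eqref{eq:NS} when the gas is initially disturbed everywhere, in a statistically homogeneous way.

Small localized disturbances are well understood. Each $u_i$ approaches a self-similar solution of a viscous Burgers equation, the diffusion wave~\cite{Kawashima,Zeng,LZ97}. Van Baalen, Popovi\'c and Wayne~\cite{vBPW} computed the subsequent terms in an $L^2$ setting. Koike~\cite{Koike} obtained an expansion to every order with pointwise remainders, and Li, Wang, Song and Xu~\cite{LWSX} reached the limiting rate of that expansion up to a logarithm. A diffusion wave has height $t^{-1/2}$ and width $t^{1/2}$. Its Reynolds number therefore stays small if it is small initially, and this is what permits perturbation around the linearized equations.

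A different picture is expected for homogeneous random data. For the Burgers equation itself, shocks of height $t^{-1/3}$ form at mutual distances $t^{2/3}$, and the mean energy decays like $t^{-2/3}$ rather than at the diffusive rate $t^{-1/2}$; see~\cite{Burgers,Kida,Woy}. The limiting field was computed by Groeneboom~\cite{Groeneboom}. In 1974, Tatsumi and Tokunaga~\cite{TT} argued by a formal expansion that weak 1D turbulence in a compressible fluid reduces to two such Burgers fields. See~\cite{GS} for direct simulations of decaying acoustic turbulence.

Three difficulties stand in the way of a proof. The Reynolds number grows like $t^{1/3}$, however small the data are. The two families never separate, and in the equation for $u_1$ the terms $u_1u_2$ and $u_2^2$ are as large as $u_1^2$ for all time. Finally, a typical sample contains arbitrarily long atypical stretches. We have no maximum principle for~\eqref{eq:NS} that keeps the solution small there.

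We prove that the predicted picture is correct for~\eqref{eq:NS} with small mean energy. The viscosity and the law of the data are fixed, and the only limit taken is $t\to\infty$. Each $u_i$ is trapped between two translates of the Burgers flow with the same initial data, with shifts and errors smaller than the natural scales by a power of $t$ (Theorem~\ref{thm:main}). This gives the $t^{-2/3}$ law with its exact constant, and the scaling limit of the flow. As far as we know, no decay rate had been proved for such data.

The proof has two main parts. The first is a deterministic decoupling estimate for flows of amplitude $M$, valid for times up to any fixed power of $1/M$ (Proposition~\ref{prop:decoupling}). An approximate Oleinik inequality for one family allows us to average out its effect on the other. The other family then follows a Burgers flow, and so satisfies an approximate Oleinik inequality on a larger scale. We iterate this. The second part shows that defects, inside which only crude polynomial bounds are known, disappear in polynomial time (Proposition~\ref{prop:healing}). The reason is that a defect collects roughly $t^{1/3}$ energy from its decaying surroundings, whereas viscosity alone makes a flow small as soon as its energy is much less than $t^{1/2}$. An induction on scales joins the two parts.

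We add some comments on related work and on borrowed ideas. Large finite-energy solutions and their convergence to equilibrium go back to Kanel'~\cite{Kanel}, whose energy we use in a localized form. See~\cite{LL} for the heat-conducting gas and~\cite{Danchin} for decay in critical spaces. For inviscid systems, Glimm and Lax~\cite{GL} proved decay of small bounded solutions of $2\times2$ systems, and DiPerna and Majda~\cite{DM} justified the Burgers approximation as the amplitude tends to zero. Integration across the other family, and the viscous correction with coefficient $\nu/(4c)$, appear in~\cite{LZ97,Koike}. We use them as correctors in a comparison argument, in the spirit of Evans~\cite{Evans}. We also use the relative entropy of Dafermos~\cite{Dafermos} and the scheme of multiscale analysis of Fr\"ohlich and Spencer~\cite{FS}.

Section~\ref{sec:results} contains the statements and Section~\ref{sec:proof} the proofs. The appendix collects the basic estimates for non-decaying solutions.

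\section{Main results}\label{sec:results}
We first describe the data and the Burgers flows that serve as asymptotic profiles.

\subsection{Random data and Burgers flows}
Set
\[
\Ln{f}=\sup_x\|f\|_{L^2(x,x+1)},\qquad \Hn{f}=\|f\|_\infty+\Ln{f_x}.
\]
For $A\ge2$, let $\mathcal X_A$ be the set of $U_0=(v_0-1,u_0)$ with $\Hn{U_0}\le A$ and $v_0\ge1/A$. We make the following assumption, where $\ell_0\ge1$.
\begin{itemize}
\item[(H)] $U_0$ is a random element of $\mathcal X_A$ whose law is invariant under integer translations, and $\E\int_0^1U_0\,dx=0$. The restrictions of $U_0$ to any two sets at distance at least $\ell_0$ are independent.
\end{itemize}
The basic example is $U_0=\sum_jX_j\varphi(\cdot-j)$, with a bump function $\varphi$ and i.i.d.\ bounded centered vectors $X_j$. Under (H), the limits
\[
\sigma_i^2=\lim_{n\to\infty}\frac1n\,\E\Bigl(\int_0^nu_i(x,0)\,dx\Bigr)^2,\qquad\sigma_i\ge0,
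\]
exist. Let $\theta_i$ be the bounded solution of
\begin{equation}\label{eq:theta}
\partial_t\theta_i+\lambda_i\partial_x\theta_i+\partial_x(\theta_i^2/2)=\frac\nu2\partial_x^2\theta_i,\qquad\theta_i(x,0)=u_i(x,0).
\end{equation}
For a two-sided standard Brownian motion $\mathsf B$, put
\[
\Theta_\sigma(x)=\partial_x\min_{z\in\R}\Bigl\{\sigma\mathsf B(z)+\frac{(x-z)^2}{2}\Bigr\},\qquad
\mathsf Z=\operatorname*{arg\,min}_{z\in\R}\{\mathsf B(z)+z^2\}.
\]
Thus $\Theta_\sigma$ is the entropy solution at time $1$ of the inviscid Burgers equation with white noise data. The variable $\mathsf Z$ has Chernoff's distribution, and $\E\mathsf Z^2\approx0.2636$~\cite{GW}. By Brownian scaling, $\Theta_\sigma(x)$ has the law of $(2\sigma)^{2/3}\mathsf Z$.

The next fact is classical in the theory of Burgers turbulence (cf.~\cite{Woy}). We include a short proof in Section~\ref{sec:burgers}.

\begin{prop}\label{prop:burgers}
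Assume \textup{(H)} and let $1\le q<\infty$. As $t\to\infty$, the pair $(t^{1/3}\theta_i(t^{2/3}\cdot,t))_{i=1,2}$ converges in law in $L^q_{\rm loc}(\R)$ to $(\Theta_{\sigma_1},\Theta_{\sigma_2})$, built from two independent Brownian motions. Moreover,
\[
\lim_{t\to\infty}t^{q/3}\,\E\int_0^1|\theta_i(x,t)|^q\,dx=(2\sigma_i)^{2q/3}\,\E|\mathsf Z|^q.
\]
\end{prop}

\subsection{Pointwise asymptotics and the decay law}
For every $U_0\in\mathcal X_A$, problem~\eqref{eq:NS} has a unique global solution (Lemma~\ref{lem:crude}). Its mean energy per unit mass is
\[
E(t)=\E\int_0^1\Bigl(\frac{u^2}{2}+P(v)\Bigr)(x,t)\,dx,\qquad P(v)=\int_1^v(1-p(s))\,ds.
\]

\begin{thm}\label{thm:main}
There is an absolute constant $\mu>0$ with the following property. Assume \textup{(H)} and one of the following conditions:
\begin{itemize}
\item[(a)] $E(0)$ is sufficiently small, depending on $\gamma,\nu,A,\ell_0$;
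\item[(b)] $\Hn{U_0}\le\eps$ almost surely and $\ell_0\le\eps^{-K}$, where $K\ge1$ is arbitrary and $\eps$ is sufficiently small, depending on $\gamma,\nu,K$.
\end{itemize}
Then for every $\eta>0$ there are $b,C>0$ such that, for all large $t$, the following holds with probability at least $1-\exp(-t^b)$. For $|x|\le t$ and $i=1,2$,
\begin{gather}
|U(x,t)|\le t^{-1/3+\eta},\label{eq:main1}\\
\theta_i(x+t^{2/3-\mu},t)-Ct^{-1/3-\mu}\le u_i(x,t)\le\theta_i(x-t^{2/3-\mu},t)+Ct^{-1/3-\mu}.\label{eq:main2}
\end{gather}
\end{thm}

The shifts in~\eqref{eq:main2} allow for small displacements of the shocks. They disappear on averaging.

\begin{cor}\label{cor:limit}
Under the assumptions of Theorem~\ref{thm:main}, for $1\le q<\infty$ and $t\ge1$,
\begin{equation}\label{eq:Lq}
\E\int_0^1|u_i-\theta_i|^q(x,t)\,dx\le C_q\,t^{-q/3-\mu/4}.
\end{equation}
Hence both conclusions of Proposition~\ref{prop:burgers} hold with $u_i$ in place of $\theta_i$.
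\end{cor}

\begin{proof}
Let $h=t^{2/3-\mu}$ and $g=\theta_i(x-h,t)-\theta_i(x+h,t)+C'h/t$ with $C'$ large. Since $\partial_x\theta_i\le1/t$, we always have $g\ge0$, and~\eqref{eq:main2} implies $|u_i-\theta_i|\le g$. The function $\E\theta_i(\cdot,t)$ is $1$-periodic, so $\E\int_0^1g\,dx=C'h/t$. The exceptional event is negligible by the polynomial bound~\eqref{eq:crude}. Thus $\E\int_0^1|u_i-\theta_i|\,dx\le Ct^{-1/3-\mu}$. By~\eqref{eq:main1} and Proposition~\ref{prop:burgers}, the moment of order $2q-1$ is $O(t^{(2q-1)(\eta-1/3)})$. The Cauchy--Schwarz inequality gives~\eqref{eq:Lq} when $\eta$ is small. The last assertion follows by stationarity.
\end{proof}

\begin{cor}\label{cor:energy}
Under the assumptions of Theorem~\ref{thm:main},
\[
\lim_{t\to\infty}t^{2/3}E(t)=\frac{4\,\E\mathsf Z^2}{(\gamma+1)^2}\Bigl[(2\sigma_1)^{4/3}+(2\sigma_2)^{4/3}\Bigr].
\]
\end{cor}

\begin{proof}
For $|U|\le1/2$ we have $u^2/2+P(v)=4(\gamma+1)^{-2}(u_1^2+u_2^2)+O(|U|^3)$. Apply~\eqref{eq:main1} and Corollary~\ref{cor:limit}, and use~\eqref{eq:crude} on the exceptional event.
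\end{proof}

\begin{rem}
The limit is positive unless $\sigma_1=\sigma_2=0$. It does not involve $\nu$, although viscosity is the only source of dissipation.
\end{rem}

\begin{rem}
Condition (a) allows disturbances of arbitrary strength $A$, provided they are sparse. Condition (b) allows the initial Reynolds number $\eps\ell_0/\nu$ to be any fixed power of the inverse Mach number. These conditions serve only to verify the criterion~\eqref{eq:criterion} at a single time. We do not know whether that criterion follows from (H) alone. The exponent $\mu$ given by the proof is very small.
\end{rem}

\section{Proof}\label{sec:proof}
Introduce potentials by $\Phi_x=v-1$, $\Phi_t=u$, $\Psi_x=u$ and $\Psi_t=1-p+\nu u_x/v$. The function $W_i=\frac{\gamma+1}{4}(\Psi-\lambda_i\Phi)$ is a primitive of $u_i$, and
\begin{equation}\label{eq:W}
(\partial_t+\lambda_i\partial_x)W_i=\frac{\gamma+1}{4}(\nu u_x+N),\qquad N=1-p-c^2(v-1)-\nu\frac{v-1}{v}u_x.
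\end{equation}
For $|U|\le1/2$, the right-hand side of the first equation equals
\begin{equation}\label{eq:rhs}
\frac\nu2\partial_x(u_1+u_2)-\frac12(u_1-u_2)^2+O(|U|^3+|U||u_x|).
\end{equation}
We write $i'=3-i$ and
\begin{gather*}
\nabla_hf(x)=\frac{f(x+h)-f(x)}{h},\qquad[f]=\sup_{I}|I|^{-1/2}\Bigl|\int_If\,dx\Bigr|,\\
\Delta(t)=\max_i\|W_i(\cdot+\lambda_it,t)-W_i(\cdot,0)\|_\infty,
\end{gather*}
where $I$ runs over bounded intervals. In Sections~\ref{sec:decoupling}--\ref{sec:healing} all solutions have $H^1(\R)$ data. The constants there depend only on $\gamma,\nu,A$ and the exponent $K$ in the statement; they never depend on the $H^1(\R)$-norm.

\subsection{Estimates of the Burgers flows}\label{sec:burgers}
For Lipschitz $f$, the Cole--Hopf formula
\[
S_tf(x)=-\nu\log\int_\R\frac{1}{\sqrt{2\pi\nu t}}\exp\Bigl(-\frac{(x-z)^2}{2\nu t}-\frac{f(z)}{\nu}\Bigr)dz
\]
solves $V_t+\frac12V_x^2=\frac\nu2V_{xx}$. In particular, $\theta_i(x+\lambda_it,t)=\partial_xS_t[W_i(\cdot,0)](x)$. The semigroup $S_t$ preserves order and commutes with translations and with the addition of constants. It is therefore a contraction in the supremum norm and preserves every modulus of continuity. The formula also gives Oleinik's inequality
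\begin{equation}\label{eq:oleinik}
\partial_x^2S_tf\le1/t,
\end{equation}
and, for constants $a$, $D$ and $m\ge0$,
\begin{equation}\label{eq:cone}
|f(z)-a|\le D+m|z-x|\ \text{ for all }z\quad\Longrightarrow\quad|S_tf(x)-a|\le D+m^2t+2\nu.
\end{equation}
For~\eqref{eq:cone}, use Jensen's inequality in one direction and $e^{|s|}\le e^s+e^{-s}$ in the other.

\begin{proof}[Proof of Proposition~\ref{prop:burgers}]
Let $B_{i,t}(z)=t^{-1/3}[W_i(t^{2/3}z-\lambda_it,0)-W_i(-\lambda_it,0)]$. Then $t^{1/3}\theta_i(t^{2/3}x,t)=F_{i,t}'(x)$, where $F_{i,t}$ is $S_1B_{i,t}$ with $\nu$ replaced by $\nu t^{-1/3}$.

By Donsker's theorem for finitely dependent sequences~\cite{Billingsley}, $B_{i,t}$ converges in law, locally uniformly, to $\sigma_i\mathsf B$. On a fixed compact set, $B_{1,t}$ and $B_{2,t}$ are independent for large $t$. Splitting into independent subsequences and using Doob's inequality, we see that the $L^q(\mathbb P)$-norm of $\sup_{|z|\le2^k}|B_{i,t}|$ is at most $C_q2^{k/2}$. Hence all moments of $G_t=\max_i\sup_z|B_{i,t}(z)|/(1+|z|)$ are bounded for $t\ge1$. By~\eqref{eq:cone} and~\eqref{eq:oleinik},
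\[
|F_{i,t}|+|F_{i,t}'|\le C_R(1+G_t)^2\quad\text{on }[-R,R].
\]
Passing to subsequences and using Skorokhod's representation, we may assume that $B_{i,t}$ and $G_t$ converge almost surely. Laplace's method gives $F_{i,t}(x)\to\min_z\{\sigma_i\mathsf B(z)+(x-z)^2/2\}$. The derivatives converge almost everywhere because $F_{i,t}''\le1$. The displayed bound now gives convergence in $L^q_{\rm loc}$ and of the moments. The last assertion follows because $\E|\theta_i(\cdot,t)|^q$ is $1$-periodic.
\end{proof}

\subsection{Decoupling at large Reynolds numbers}\label{sec:decoupling}
This subsection proves the following estimate.

\begin{prop}\label{prop:decoupling}
For each $K\ge2$ there is $\kappa=\kappa(K)\in(0,1/80]$ such that the following holds for small $M$. Let $M^{-1.8}\le r\le M^{-K}$ and $t=t_1+r$. Suppose that $\Hn{U}\le M$ on the time interval $[t_1-M^{1/4}r-M^{-1.9},\,t]$, and put $V=S_r[W_i(\cdot,t_1)]$. Then for each $x$ there is $y$ such that
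\begin{gather}
|y-(x-\lambda_ir)|\le1+C|W_{i'}(x,t)-W_{i'}(x-\lambda_ir,t_1)|,\label{eq:shift}\\
\nabla_hV(y)-\frac hr\le u_i(x,t)\le\nabla_{-h}V(y)+\frac hr\qquad\text{for all }h\ge M^{1+\kappa}r.\label{eq:dec}
\end{gather}
\end{prop}

Call the flow \emph{regular} on a time interval if $\|U\|_\infty\le M$ and $\Ln{U_x}\le M^{1.9}$ there. Let $\cW_i$ and $a_i=\partial_x\cW_i$ be the mollifications of $W_i$ and $u_i$ in $x$ on the scale $M^{-1/2}$. For a regular flow,
\begin{equation}\label{eq:sizes}
\begin{gathered}
a_i=O(M),\quad\partial_xa_i=O(M^{1.9}),\quad\partial_x^2a_i=O(M^{2.4}),\\
u_i-a_i=O(M^{1.4}),\quad W_i-\cW_i=O(M^{1/2}).
\end{gathered}
\end{equation}
Mollifying~\eqref{eq:W} and using~\eqref{eq:rhs}, we get
\begin{gather}
(\partial_t+\lambda_i\partial_x)\cW_i+\tfrac12(a_1-a_2)^2=\tfrac\nu2\partial_x(a_1+a_2)+O(M^{2.4}),\label{eq:moll}\\
(\partial_t+\lambda_i\partial_x)\cW_i=O(M^{1.9}),\qquad(\partial_t+\lambda_i\partial_x)a_i=O(M^{2.4}).\label{eq:transport}
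\end{gather}

We consider two properties of the flow at a time $t$. Each is required for all $x$ and for $i=1,2$. The approximate Oleinik inequality $\mathrm O(h,\omega)$ is
\[
\nabla_h\cW_i(x,t)-\omega M\le a_i(x,t)\le\nabla_{-h}\cW_i(x,t)+\omega M.
\]
The Burgers approximation $\mathrm B(r,\omega)$ is
\[
|\cW_i(x+z,t)-\cW_i(x,t)-\mathcal V(y+z)+\mathcal V(y)|\le\omega M^2r\qquad(|z|\le Mr),
\]
where
\[
\mathcal V=S_r[\cW_i(\cdot,t-r)],\qquad y=x-\lambda_ir+\frac{\cW_{i'}(x,t)-\cW_{i'}(x-\lambda_ir,t-r)}{2\lambda_i}.
\]
The key point is that the first property at length $M^{3/2}r$ implies the second at the much larger length $Mr$.

\begin{lem}\label{lem:OB}
Let $r\ge M^{-1.8}$ and $M^{0.1}\le\omega\le1$. If the flow is regular and satisfies $\mathrm O(M^{3/2}r,\omega)$ throughout a time interval of length $r$, then $\mathrm B(r,C\omega)$ holds at the end of that interval.
\end{lem}

\begin{proof}
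We treat $i=1$. For $i=2$, exchange the indices and replace $c$ by $-c$. After a translation, the time interval is $[0,r]$ and the point under consideration is $x=cr$. Put
\[
h=M^{3/2}r,\qquad\rho=M^{4/5}r,\qquad\mathcal S=\{(x,t):0\le t\le r,\ |x-ct|\le\rho\}.
\]
Note that $1\le h\le\rho$ and $M\rho\ge1$.

\emph{Step 1: removing $\partial_xa_2$ and $a_1a_2$.}
Let $\widetilde W=\cW_1-\frac{\nu}{4c}a_2$. By~\eqref{eq:transport}, $(\partial_t+c\partial_x)a_2=2c\,\partial_xa_2+O(M^{2.4})$. Hence~\eqref{eq:sizes} and~\eqref{eq:moll} give
\begin{equation}\label{eq:Wtilde}
\widetilde W_t+(c-a_2)\widetilde W_x+\tfrac12\widetilde W_x^2-\tfrac\nu2\widetilde W_{xx}=-\tfrac12a_2^2+O(M^{2.4}).
\end{equation}
Let $V(\cdot,t)=S_t[\cW_1(\cdot,0)]$. The maximum principle for $V_y$ and $V_t$ gives $V_y=O(M)$ and $V_t=O(M^{1.9})$, and so $V_{yy}=O(M^{1.9})$. The phase
\[
y(x,t)=x-ct+\frac{\cW_2(x,t)-\cW_2(0,0)}{2c}
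\]
satisfies $y_x=1+a_2/(2c)$ and $y_{xx}=O(M^{1.9})$. By~\eqref{eq:transport}, it also satisfies $y_t+(c-a_2)y_x=O(M^{1.9})$. Thus $\widehat V(x,t)=V(y(x,t),t)$ solves~\eqref{eq:Wtilde} with right-hand side $O(M^{2.9})$. For $Z=\widetilde W-\widehat V$ we obtain
\begin{equation}\label{eq:Z}
\mathcal LZ=-\tfrac12a_2^2+O(M^{2.4}),\qquad\mathcal L=\partial_t+\tilde c\,\partial_x-\tfrac\nu2\partial_x^2,
\end{equation}
where $\tilde c=c-a_2+\frac12(\widetilde W_x+\widehat V_x)=c+O(M)$. On the bottom of $\mathcal S$ we have $|Z|\le CM+CM^2\rho\le C\omega M^2r$. Since $(\partial_t+c\partial_x)Z=O(M^{1.9})$, we have $|Z|\le CM^{1.9}r$ in all of $\mathcal S$.

\emph{Step 2: freezing the other family.}
Choose a smooth $s\colon\R\to[0,r]$ with $|s'|\le C$ such that $|s(x+ct)-t|\le C\rho$ whenever $0\le t\le r$ and $|x-ct|\le2\rho$. A smooth truncation of $\xi/(2c)$ will do. Define
\[
\alpha(\xi)=\nabla_h\cW_2(\xi-cs(\xi),s(\xi)).
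\]
Then $\alpha=O(M)$ and $\alpha'=O(M^{1.9})$. At the points $(x,t)$ just described, \eqref{eq:transport} gives
\[
|\nabla_h\cW_2(x,t)-\alpha(x+ct)|\le CM^{1.9}\rho/h=CM^{1.2}.
\]
Write $\xi=x+ct$. Property $\mathrm O(h,\omega)$ now yields
\[
\alpha(\xi)-C_1\omega M\le a_2(x,t)\le\alpha(\xi-h)+C_1\omega M\quad\text{in }\mathcal S.
\]
Therefore $|a_2-\alpha(\xi)|\le g(\xi):=\alpha(\xi-h)-\alpha(\xi)+3C_1\omega M$, and~\eqref{eq:Z} becomes
\[
|\mathcal LZ+\tfrac12\alpha(\xi)^2|\le C_2Mg(\xi)+CM^{2.4}\quad\text{in }\mathcal S.
\]

\emph{Step 3: comparison.}
Introduce the correctors
\[
k_1=-\frac1{4c}\int_0^{x+ct}\alpha^2\,d\xi,\qquad k_2=\frac{C_2M}{2c}\int_0^{x+ct}g\,d\xi.
\]
They satisfy $\mathcal Lk_1=-\frac12\alpha^2+O(M^{2.9})$ and $\mathcal Lk_2=C_2Mg+O(M^{2.9})$. We have $|k_1|\le CM^2r$ in $\mathcal S$, and $|k_1|\le CM^2\rho$ on its bottom. The integral of $g$ telescopes, so
\[
|k_2|\le CM^2(h+\omega r)\le C\omega M^2r\quad\text{in }\mathcal S.
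\]
The barrier $k_3=M^{1.9}r(x-ct)^2/\rho^2$ satisfies $|\mathcal Lk_3|\le CM^{1.9}r(M\rho+1)/\rho^2\le CM^{2.1}$ in $\mathcal S$. Choose $C_3$ large and then $C_4$ large. The two functions
\[
\pm(Z-k_1)-k_2-C_3k_3-C_4\omega M^2(t+r)
\]
are then subsolutions for $\mathcal L$, and they are nonpositive on the parabolic boundary of $\mathcal S$. They are therefore nonpositive in $\mathcal S$.

On the segment $t=r$, $|x-cr|\le Mr$ we have $k_3\le M^{2.3}r$, so $|Z-k_1|\le C\omega M^2r$ there. On this segment $k_1$ varies by $O(M^3r)$, and $y(cr+z,r)=y(cr,r)+z+O(M^2r)$. Since $V_y=O(M)$ and $\widetilde W-\cW_1=O(M)$, property $\mathrm B(r,C\omega)$ follows.
\end{proof}

\begin{lem}\label{lem:cascade}
For each $K\ge2$ there is $\kappa\in(0,1/20]$ such that the following hold for small $M$ and $0<r\le M^{-K}$.
\begin{itemize}
\item[(i)] If $r\ge M^{-1.8}$ and the flow is regular on $[t-r-M^{1/4}r,t]$, then $\mathrm B(r,M^\kappa)$ holds at time $t$.
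\item[(ii)] If the flow is regular on $[t-r,t]$, then $\mathrm O(h,M^{\kappa/3})$ holds at time $t$ for $0<h\le\frac12M^{1+\kappa/2}r$.
\end{itemize}
\end{lem}

\begin{proof}
By~\eqref{eq:sizes},
\begin{equation}\label{eq:trivial}
|\nabla_{\pm h}\cW_i-a_i|\le CM^{1.9}h.
\end{equation}
For $r\le M^{-2}$ this gives $\mathrm O(M^{3/2}r,M^{0.1})$. Lemma~\ref{lem:OB} then proves (i) with $(K,\kappa)=(2,1/20)$.

Next we show that (i) implies (ii) with the same $(K,\kappa)$. For $\frac12M^{-0.8}\le h'\le h$, apply (i) with $r'=h'M^{-1-\kappa/2}\in[M^{-1.8},r/2]$ and $z=\pm h'$. By~\eqref{eq:oleinik}, for all $x$,
\[
\cW_i(x+h',t)-2\cW_i(x,t)+\cW_i(x-h',t)\le\frac{h'^2}{r'}+2M^{2+\kappa}r'=3M^{1+\kappa/2}h'.
\]
It follows that
\[
\nabla_{2h'}\cW_i\le\nabla_{h'}\cW_i+2M^{1+\kappa/2},\qquad\nabla_{-2h'}\cW_i\ge\nabla_{-h'}\cW_i-2M^{1+\kappa/2}.
\]
Halve $h$ until it is at most $M^{-0.8}$, which takes $O(\log(1/M))$ steps, and then use~\eqref{eq:trivial}. The total error is at most $M^{1+\kappa/3}$. This proves (ii).

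Finally, assume (ii) for $(K,\kappa)$. Let $M^{-1.8}\le r\le M^{-K-1/4}$, and let the flow be regular on $[t-r-M^{1/4}r,t]$. Applying (ii) with $M^{1/4}r$ in place of $r$ gives $\mathrm O(M^{3/2}r,M^{\kappa/3})$ throughout $[t-r,t]$. Lemma~\ref{lem:OB} yields (i) for $(K+1/4,\kappa/4)$. Every $K$ is reached in finitely many steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decoupling}]
By Lemma~\ref{lem:gradient}, the flow is regular on $[t_1-M^{1/4}r,t]$. Let $\kappa_1$ be the exponent in Lemma~\ref{lem:cascade}, and put $\kappa=\kappa_1/4$ and $h_0=\frac12M^{1+\kappa_1/2}r$. Take $y$ and $\mathcal V$ as in property $\mathrm B$; then~\eqref{eq:shift} holds. Parts (ii) and (i) of the lemma, followed by~\eqref{eq:oleinik}, give for $h\ge h_0$
\[
u_i(x,t)\ge\nabla_{h_0}\mathcal V(y)-CM^{1+\kappa_1/3}\ge\nabla_h\mathcal V(y)-\frac{h}{2r}-CM^{1+\kappa_1/3}.
\]
Replacing $\mathcal V$ by $V$ costs $CM^{1/2}/h$, by~\eqref{eq:sizes}. For $h\ge M^{1+\kappa}r$, both $M^{1+\kappa_1/3}$ and $M^{1/2}/h$ are $o(h/r)$ as $M\to0$. This proves the lower bound in~\eqref{eq:dec}. The upper bound is obtained in the same way.
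\end{proof}

\subsection{Decay in the absence of defects}
We next treat small data whose integrals obey a square-root bound on every interval.

\begin{prop}\label{prop:decay}
Let $K\ge1$, let $\eps$ be small depending on $K$, and let $1\le B\le\eps^{-K}$. Suppose that $\Hn{U_0}\le\eps$ and $[U_0]\le B$. Put $m(t)=\min\{\eps,B^{2/3}t^{-1/3}\}$. Then for all $t\ge0$,
\begin{equation}\label{eq:decay}
\Hn{U(t)}\le Cm(t),\qquad\Delta(t)\le C\Bigl[\sqrt{1+t}\,m(t)+t\,m(t)^2\log\frac1{m(t)}\Bigr].
\end{equation}
\end{prop}

\begin{proof}
Fix $\Lambda\ge2$ and assume that $\|U(s)\|_\infty\le\Lambda m(s)$ on $[0,t]$. We show that~\eqref{eq:decay} holds on $[0,t]$ with a constant $C_\Lambda$. We then show that $\|U(t)\|_\infty\le Cm(t)$ with $C$ independent of $\Lambda$, provided $\eps$ is small in terms of $\Lambda$. The proposition follows by continuity in time.

Apply Lemma~\ref{lem:damping} on $[0,s]$. When $m(s)<\eps$, so that $s>\eps^{-3}$ and $m(s)\ge s^{-1/3}$, apply it again on $[s/2,s]$. This gives $\Hn{U(s)}\le C\Lambda m(s)$. Lemma~\ref{lem:gradient} on $[s/2,s]$ then gives
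\[
\Ln{U_x(s)}\le C_\Lambda\bigl[(1+s)^{-1/2}m(s)+m(s)^2\log(1/m(s))\bigr].
\]
Average~\eqref{eq:W} over a unit interval and integrate along lines of speed $\lambda_i$. The result is
\[
\Delta(s)\le C_\Lambda\eps+C\int_0^s\bigl(\Ln{u_x}+\|U\|_\infty^2\bigr)\,ds'.
\]
We have $m(s')\le(s/s')^{1/3}m(s)$ for $s'\le s$, and $\eps\le\sqrt{1+s}\,m(s)$. The bound for $\Delta$ in~\eqref{eq:decay} follows.

Now let $m=m(t)$, and let $\kappa=\kappa(4K+6)$ be as in Proposition~\ref{prop:decoupling}. Suppose first that $tm^2<m^{\kappa/6}$. Then $m=\eps$, since otherwise $tm^3=B^2\ge1$. Estimate~\eqref{eq:short} with $\tau=\Lambda^{-2}$ gives $\|U(t)\|_\infty\le C\eps+C_\Lambda\eps^{1+\kappa/12}\le Cm$.

Suppose next that $tm^2\ge m^{\kappa/6}$. Put $t_1=m^\kappa t$ and $r=t-t_1$. Then $m(t_1)\le m^{1-\kappa/3}$, and so
\[
\Delta(t_1)\le C_\Lambda\bigl[(m^{\kappa/3}tm^2)^{1/2}+m^{\kappa/3}tm^2\log(1/m)\bigr]\le tm^2.
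\]
On $[t_1/2,t]$ we have $\Hn U\le M:=C_\Lambda m^{1-\kappa/3}$, and $m\le M\le m^{1/2}$. Moreover,
\[
M^{-1.8}\le r\le B^2m^{-3}\le M^{-4K-6},\qquad M^{1/4}r+M^{-1.9}\le t_1/2,\qquad M^{1+\kappa}\le m.
\]
Thus Proposition~\ref{prop:decoupling} applies with $h=tm$. Since $S_r$ preserves moduli of continuity,
\[
|u_i(x,t)|\le C\min\{\eps,Bh^{-1/2}\}+\frac{2\Delta(t_1)}{h}+\frac hr\le Cm.\qedhere
\]
\end{proof}

\subsection{Healing of defects}\label{sec:healing}
Data satisfying (H) typically have $[U_0]=\infty$, so Proposition~\ref{prop:decay} cannot be applied to them directly. We need a version that tolerates regions where no smallness is known.

\begin{prop}\label{prop:healing}
For each $K\ge1$ there is $\Gamma\ge1$ such that the following holds for large $T$. Let $U_0\in\mathcal X_{2A}\cap H^1(\R)$ with $[U_0]\le T$. Suppose that
\[
|U|\le2T^{-1/4}\quad\text{on }[j-2,j+2]\times[T/2,T]
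\]
for all integers $j$ outside a set $\mathcal B$ with at most $T^K$ elements. Then for all $t\ge2$,
\begin{equation}\label{eq:healed}
\Hn{U(t)}\le T^\Gamma t^{-1/3},\qquad\Delta(t)\le T^\Gamma t^{1/3}\log t.
\end{equation}
\end{prop}

\begin{proof}
We may assume $n=\#\mathcal B\ge1$. Let $d(x)=\operatorname{dist}(x,\mathcal B)$. We use the polynomial bounds~\eqref{eq:crude} freely, and also the energy balance~\eqref{eq:balance} with its density $e$ and dissipation $\cD$.

\emph{Step 1: a comparison flow.}
Let $\bar U$ be the solution for $t\ge T$ with $\bar U(T)=\min\{1,(d-1)_+\}\,U(T)$. Lemma~\ref{lem:damping} gives $\Hn{\bar U(T)}\le CT^{-1/4}$, and~\eqref{eq:crude} gives $[\bar U(T)]\le T^C$. By Proposition~\ref{prop:decay}, $\Hn{\bar U}\le CT^{-1/4}$ at all later times. Moreover, there is $T_1=T^C\ge2T$ such that
\begin{equation}\label{eq:background}
\|\bar U(t)\|_\infty\le t^{-0.31},\qquad n\le t^{0.01}\qquad(t\ge T_1).
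\end{equation}
The function $\bar v$ is uniformly H\"older continuous in $(x,t)$, because $\bar v_x$ and $\bar v_t$ are bounded in $L^2_{\rm ul}$. The interior gradient estimate for uniformly parabolic equations $\bar u_t=(a\bar u_x+g)_x$ with H\"older continuous $a,g$~\cite[Chapter~IV]{Lieberman} gives $|\bar u_x|\le C$ for $t\ge T_1$.

The prefix $\delta$ will denote the difference between a quantity for $U$ and the same quantity for $\bar U$. By~\eqref{eq:stability}, there is $R=T^C$ such that
\begin{equation}\label{eq:early}
|\delta U(x,t)|\le e^{R-d(x)/32}\qquad(T\le t\le2T_1).
\end{equation}

\emph{Step 2: the range of influence of the defects.}
For $t\ge2T_1$ set
\[
\mathcal N_t=\{x:v(x,s)\notin[1/2,2]\text{ for some }s\in[T_1,t]\}.
\]
If $v(x,\cdot)$ takes a value outside $[1/2,2]$ during a time interval $I$, then
\begin{equation}\label{eq:cost}
\int_I\bigl(|I|^{-1/2}e+|I|^{1/2}\cD\bigr)(x,s)\,ds\ge1/C.
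\end{equation}
For $|I|\ge1$, the only case we use, this is clear if $v(x,\cdot)$ stays outside $[3/4,3/2]$. Otherwise it follows from $C\sqrt{e\cD}\ge\sqrt{P(v)/v}\,|v_t|$. In particular $|\mathcal N_t|<\infty$, since the total energy is finite.

We claim that, for a suitable constant $C_0$ and $\rho(t)=|\mathcal N_t|+C_0(R+t)$,
\begin{equation}\label{eq:outside}
\|U(s)\|_{H^1(x-1,x+1)}\le Cs^{-0.31}\qquad\text{if }d(x)\ge\rho(t),\ 2T_1\le s\le t.
\end{equation}
Let $\Sigma=\nu u_x/v-p$, so that $u_t=\Sigma_x$. Define the nonnegative quantities
\[
\mathcal P=P(v)-P(\bar v)-P'(\bar v)\delta v,\qquad\mathcal R=\delta v-\bar v\log(v/\bar v).
\]
Put $\xi=\int_{T_1}^s\delta u\,ds'$ and $f=\delta v(\cdot,T_1)$, so that $\xi_x=\delta v-f$. Multiplying $\delta u_s=\delta\Sigma_x$ by $\delta u$ and by $\xi$ gives
\begin{gather}
\partial_s\bigl(\tfrac12(\delta u)^2+\mathcal P\bigr)-\partial_x(\delta u\,\delta\Sigma)+\frac\nu v(\delta u_x)^2=\nu\frac{\bar u_x\,\delta v\,\delta u_x}{v\bar v}-\bar u_x\bigl(\delta p-p'(\bar v)\delta v\bigr),\label{eq:rel1}\\
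\partial_s(\xi\,\delta u+\nu\mathcal R)-\partial_x(\xi\,\delta\Sigma)=(\delta u)^2+\delta v\,\delta p+\nu\frac{\bar u_x}{\bar v}\mathcal R+f\,\delta\Sigma.\label{eq:rel2}
\end{gather}
For $v>0$ and $\bar v\in[1/2,2]$ we have
\[
(\delta v)^2/v+|\delta p-p'(\bar v)\delta v|\le C(\mathcal P-\delta v\,\delta p).
\]
Indeed, the last bracket is comparable to $(\delta v)^2$ on compact sets, to $v^{-\gamma}$ as $v\to0$, and to $v$ as $v\to\infty$. So the right-hand side of~\eqref{eq:rel1} is at most $\frac{\nu}{2v}(\delta u_x)^2+C_1(\mathcal P-\delta v\,\delta p)$. Adding $C_1$ times~\eqref{eq:rel2} cancels the term $\delta v\,\delta p$. For
\[
\cH=\tfrac12(\delta u)^2+C_1\xi\,\delta u+C_1^2\xi^2+\mathcal P+C_1\nu\mathcal R,
\]
which is comparable to $(\delta u)^2+\xi^2+\mathcal P+\mathcal R$, we obtain
\[
\partial_s\cH-\partial_x[(\delta u+C_1\xi)\delta\Sigma]+\frac{\nu}{2v}(\delta u_x)^2\le C\cH+C_1f\,\delta\Sigma.
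\]

The flux in this inequality is controlled outside $\mathcal N_t$, where $|\delta\Sigma|\le C(|\delta u_x|+\sqrt{\cH})$. We therefore use a weight that varies only there. Let
\[
\phi(x)=\min_{j\in\mathcal B}\Bigl|\int_j^x\mathbf 1_{\R\setminus\mathcal N_t}\,dy\Bigr|.
\]
Then $|\phi'|\le\mathbf 1_{\R\setminus\mathcal N_t}$ almost everywhere, and $d-|\mathcal N_t|\le\phi\le d$. Multiply by $e^{\phi/64}$, first truncating $\phi$ at a large height. For $T_1\le s\le t$ we find
\[
\frac{d}{ds}\int e^{\phi/64}\cH\,dx\le C\int e^{\phi/64}\cH\,dx+C\int e^{d/64}|f||\delta\Sigma|\,dx.
\]
By~\eqref{eq:early}, the last term and the initial value are both at most $e^{2R}t^C$. Hence $\int e^{\phi/64}\cH\,dx\le e^{2R+Ct}$.

We also have $\cH\ge t^{-C}|\delta U|^2$ and $\Hn{\delta U}\le t^C$. If $C_0$ is large, interpolation gives $|\delta U(x,s)|\le1/t$ for $d(x)\ge\rho(t)-2$ and $T_1\le s\le t$. Now~\eqref{eq:outside} follows from~\eqref{eq:background} and Lemma~\ref{lem:damping}.

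\emph{Step 3: the energy near the defects.}
Let
\[
\Omega_t=\{d\le\rho(t)\},\qquad\mathcal E(t)=\int_{\Omega_t}e(x,t)\,dx,\qquad\mathcal F(t)=\mathcal E(t)+t^{-0.6}\rho(2t).
\]
Test~\eqref{eq:balance} with $\min\{1,(\rho(2t)+1-d)_+\}$ on $[t,2t]$. By~\eqref{eq:outside}, the flux and the initial energy outside $\Omega_t$ contribute at most $Cn\rho(2t)t^{-0.62}$. Thus
\begin{equation}\label{eq:zone}
\int_{\Omega_{2t}}e(x,s)\,dx+\int_t^s\!\int_{\Omega_{2t}}\cD\,dx\,ds'\le\mathcal F(t)\qquad(t\le s\le2t).
\end{equation}
By~\eqref{eq:outside}, $\mathcal N_{2t}\setminus\mathcal N_t\subset\Omega_{2t}$. Integrating~\eqref{eq:cost} over this set gives
\[
\rho(2t)\le\rho(t)+C_0t+C\sqrt t\,\mathcal F(t)=\rho(t)+C_0t+C\sqrt t\,\mathcal E(t)+Ct^{-0.1}\rho(2t).
\]
The last term can be absorbed. This is where we use that $\bar U$ decays faster than $t^{-1/4}$. For $Y(t)=\mathcal E(t)+t^{-0.55}\rho(t)$ we get
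\[
Y(2t)\le\mathcal F(t)+t^{-0.55}\rho(2t)\le(1+Ct^{-0.05})Y(t)+Ct^{0.45}.
\]
By~\eqref{eq:early}, $|\mathcal N_{2T_1}|\le CnR$, so $Y(2T_1)\le T^C$. Iteration along $t=2^kT_1$ gives $\mathcal F(t)\le C(T^C+t^{0.45})$. We fix such a $t\le T^C$ with $\mathcal F(t)\le Ct^{0.45}$.

\emph{Step 4: restarting the flow.}
By~\eqref{eq:zone}, there is a time $t_*\in[t,2t]$ at which
\[
\int_{\Omega_{2t}}\cD\,dx\le Ct^{-0.55},\qquad\int_{\Omega_{2t}}\sqrt{e\cD}\,dx\le Ct^{-0.05}.
\]
The function $F(v)=\int_1^v\sqrt P\,|(\sqrt p)'|\,ds$ is increasing, has size $(v-1)^2$ near $v=1$, and satisfies $|\partial_xF(v)|\le C\sqrt{e\cD}$. Integrating from $\partial\Omega_{2t}$, where~\eqref{eq:outside} holds, gives $|v-1|\le Ct^{-1/40}$. Then $|\partial_xu^2|\le C\sqrt{e\cD}$ and $|U_x|^2\le C\cD$. We conclude that
\[
\Hn{U(t_*)}\le Ct^{-1/40}.
\]
Since $[U(t_*)]\le T^C$, Proposition~\ref{prop:decay} applies from time $t_*$. Together with~\eqref{eq:crude} for times up to $2t_*$, it gives~\eqref{eq:healed}.
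\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\subsubsection{Induction on scales}
By~\eqref{eq:stability} we can fix $Q\ge2$ with the following property for all $T\ge2$:
\begin{equation}\label{eq:local}
\begin{gathered}
\text{if two data in $\mathcal X_{2A}$ agree on $[j-T^Q,j+T^Q]$, then their solutions}\\
\text{differ by at most $1/T$ on $[j-T,j+T]\times[0,T]$.}
\end{gathered}
\end{equation}
Let $U^{j,T}$ be the solution with data $\min\{1,(T^Q+1-|x-j|)_+\}\,U_0\in\mathcal X_{2A}$. Call an integer $j$ \emph{$T$-good} if
\[
|U^{j,T}|\le T^{-1/4}\quad\text{on }[j-2,j+2]\times[T/2,T],
\]
and \emph{$T$-bad} otherwise. These events are measurable by~\eqref{eq:stability}. Let $\pi(T)$ be the probability that $j$ is $T$-bad; it does not depend on $j$. Let $\Gamma$ be given by Proposition~\ref{prop:healing} with $K=Q+2$. Below, $T_*$ is a large constant depending only on $\gamma,\nu,A$.

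\begin{lem}\label{lem:prob}
Let $S\ge T\ge\max\{T_*,\ell_0^2\}$. Outside an event of probability at most
\[
CS^{2Q}e^{-T^{3/2}/C}+\bigl(3S^Q\pi(T)\bigr)^{\lfloor T\rfloor},
\]
the solution $U^{0,S}$ satisfies $[U^{0,S}(0)]\le T$ and~\eqref{eq:healed}. Here $C$ does not depend on $\ell_0$.
\end{lem}

\begin{proof}
Let $I$ have integer endpoints. Hoeffding's inequality for finitely dependent sums~\cite{Hoeffding} gives
\begin{equation}\label{eq:hoeffding}
\mathbb P\Bigl(\Bigl|\int_IU_0\,dx\Bigr|>\tfrac12T|I|^{1/2}\Bigr)\le4e^{-T^2/(C\ell_0)}.
\end{equation}
A union bound gives $[U^{0,S}(0)]\le T$, at the cost of the first term.

Integers at mutual distances greater than $3T^Q$ are bad independently. So the second term bounds the probability that $[-S^Q,S^Q]$ contains $\lfloor T\rfloor$ such bad integers. If it does not, then it contains at most $7T^{Q+1}$ bad integers in all.

Let $\mathcal B$ consist of these and of the integers within distance $T^Q+1$ of $\pm S^Q$. For $j\notin\mathcal B$, use~\eqref{eq:local} to compare $U^{0,S}$ with $U^{j,T}$ if $|j|<S^Q$, and with the zero solution otherwise. This verifies the hypothesis of Proposition~\ref{prop:healing}.
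\end{proof}

Put $\Gamma_1=13\Gamma$ and $\Gamma_2=Q\Gamma_1^2+1$. Suppose that
\begin{equation}\label{eq:criterion}
\pi(T)\le T^{-\Gamma_2}\quad\text{for some }T\ge\max\{T_*,\ell_0^2\}.
\end{equation}
Let $T^{\Gamma_1}\le S\le T^{\Gamma_1^2}$. Then $T^\Gamma(S/2)^{-1/3}\le S^{-1/4}$, so~\eqref{eq:healed} for $U^{0,S}$ implies that $0$ is $S$-good. Also $3S^Q\pi(T)\le3/T$. If $T_*$ is large, Lemma~\ref{lem:prob} gives $\pi(S)\le e^{-T}$, and hence
\begin{equation}\label{eq:pi}
\pi(S)\le\exp\bigl(-S^{1/\Gamma_1^2}\bigr)\le S^{-\Gamma_2}.
\end{equation}
In particular,~\eqref{eq:criterion} holds again at $T^{\Gamma_1}$. By induction,~\eqref{eq:pi} holds for all $S\ge T^{\Gamma_1}$.

We now verify~\eqref{eq:criterion}. In case (a), fix $T=\max\{T_*,\ell_0^2\}$ and compare $U^{0,T}$ with the zero solution by~\eqref{eq:stability}. Markov's inequality gives $\pi(T)\le C_T\,\E\int_0^1|U_0|^2dx\le C_T'E(0)$, which suffices when $E(0)$ is small.

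In case (b), take $A=2$, $B=\eps^{-K}$ and $T=B^9$. By~\eqref{eq:hoeffding} with $B$ in place of $T$, we have $[U^{0,T}(0)]\le B$ outside an event of probability $CT^{2Q}e^{-B/C}\le T^{-\Gamma_2}$. When this bound holds, Proposition~\ref{prop:decay} shows that $0$ is $T$-good, because $CB^{2/3}T^{-1/3}\le T^{-1/4}$.

\subsubsection{Conclusion of the proof}
Let $\kappa=\kappa(4)$ be as in Proposition~\ref{prop:decoupling}, and put $\mu=\kappa/32$. We may assume $\eta\le\mu/10$. Apply Lemma~\ref{lem:prob} with $S=t$ and $T=t^{\eta/(2\Gamma)}$. By~\eqref{eq:pi}, outside an event of probability $\exp(-t^b)$ the solution $U^{0,t}$ satisfies
\begin{equation}\label{eq:final}
[U(0)]\le t^{\eta/2},\quad\Hn{U(s)}\le t^{\eta/2}s^{-1/3},\quad\Delta(s)\le t^\eta s^{1/3}\qquad(2\le s\le t).
\end{equation}
It suffices to prove the theorem for this truncated solution. Indeed, by~\eqref{eq:local} the truncation changes $U(x,t)$ by at most $1/t$ for $|x|\le t$. The same is true of $\theta_i(x,t)$: it is the average of $u_i(z,0)$ against the normalized Cole--Hopf weight, which gives mass $O(e^{-t})$ to $|z|>Ct$. Estimate~\eqref{eq:main1} is now contained in~\eqref{eq:final}.

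For~\eqref{eq:main2}, set
\[
t_1=t^{1-8\mu},\qquad r=t-t_1,\qquad M=t^{-1/3+4\mu},\qquad h=\tfrac12t^{2/3-\mu}.
\]
By~\eqref{eq:final}, $\Hn U\le M$ on $[t_1/2,t]$. The hypotheses of Proposition~\ref{prop:decoupling} hold with $K=4$, and $h\ge M^{1+\kappa}r$. Let $V$ and $y$ be as in that proposition. Put $F=S_t[W_i(\cdot,0)]$, so that $\theta_i(x,t)=F'(x-\lambda_it)$.

Since $|z|^{1/2}\le t_1^{1/3}+t_1^{-1/3}|z|$, estimate~\eqref{eq:cone} gives $\|S_{t_1}[W_i(\cdot,0)]-W_i(\cdot,0)\|_\infty\le Ct^\eta t_1^{1/3}$. As $S_r$ is a contraction,
\[
\|V(\cdot+\lambda_it_1)-F\|_\infty\le\Delta(t_1)+Ct^\eta t_1^{1/3}\le h^2/t.
\]
By~\eqref{eq:shift} and~\eqref{eq:final}, the point $y'=y-\lambda_it_1$ satisfies $|y'-(x-\lambda_it)|\le Ct^{1/2+\eta}\le h$. Using~\eqref{eq:dec} and then $F''\le1/t$, we obtain
\[
u_i(x,t)\ge\nabla_hF(y')-Ch/t\ge\theta_i(x+2h,t)-Ch/t.
\]
In the same way, $u_i(x,t)\le\theta_i(x-2h,t)+Ch/t$. This proves Theorem~\ref{thm:main}.\qed

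\appendix
\section{Lemmas on flows with non-decaying data}
The effective velocity $w=u-\nu v_x/v$ satisfies
\begin{equation}\label{eq:w}
w_t=-p_x=\frac{\gamma p}{\nu}(u-w).
\end{equation}
Adding the energy identities for $u$ and for $w$ gives a local form of the identity of Kanel'~\cite{Kanel}:
\begin{equation}\label{eq:balance}
\partial_te+\partial_x\mathcal Q+\cD=0,
\end{equation}
where
\[
e=\frac{u^2+w^2}{2}+2P(v),\qquad\mathcal Q=2u(p-1)-\nu\frac{uu_x}{v},\qquad\cD=\nu\frac{u_x^2}{v}+\frac{4\nu}{\gamma}(\partial_x\sqrt p)^2.
\]
Let $\chi$ be a smooth cutoff of fixed shape, supported in an interval $I$. Multiply the momentum equation by $-(\chi^2u_x)_x$, and estimate $\int\chi^2u_x^2v_x^2\,dx$ by means of $\|\chi u_x\|_\infty^2\le2\|\chi u_x\|_{L^2}\|(\chi u_x)_x\|_{L^2}$. This gives
\begin{equation}\label{eq:H1}
\frac{d}{dt}\int\chi^2u_x^2\,dx+\frac1L\int\chi^2u_{xx}^2\,dx\le L\int_I(u_x^2+v_x^2)\,dx,
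\end{equation}
where $L$ is polynomial in $\sup_I(v+1/v)$ and $\|v_x\|_{L^2(I)}$.

\begin{lem}\label{lem:crude}
For $U_0\in\mathcal X_A$, problem~\eqref{eq:NS} has a unique global solution for which $\Hn U$ and $\|1/v\|_\infty$ are locally bounded in time. There is $C=C(\gamma,\nu,A)$ such that, for $T\ge2$ and $0\le t\le T$,
\begin{equation}\label{eq:crude}
\Hn{U(t)}+\|1/v(t)\|_\infty+\Delta(t)\le T^C.
\end{equation}
If two solutions $U,\bar U$ on $[t_0,T]\subset[0,T]$ both obey the bound on the first two terms, then for $t_0\le t\le T$ and a larger constant $C'$,
\begin{equation}\label{eq:stability}
|U-\bar U|(x,t)\le\exp(T^{C'})\Bigl(\int e^{-|x-y|}|U-\bar U|^2(y,t_0)\,dy\Bigr)^{1/32}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: local energy.}
Assume first that $U_0\in H^1(\R)$. The classical finite-energy theory~\cite{Kanel,AKM} gives a global solution with $U\in C([0,\infty);H^1)$, with $u_{xx}\in L^2(\R\times(0,T))$, and with $v,1/v$ bounded. Put
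\[
d(r)=1+\frac1r\sup_{|I|=r}\Bigl(\sup_{t\le T}\int_Ie\,dx+\int_0^T\!\!\int_I\cD\,dx\,dt\Bigr).
\]
Then $d(r)\to1$ as $r\to\infty$. Fix $I$ with $|I|=r$. Write $d=d(3r)$ and $\ell=11AT\sqrt d$, and suppose that $r\ge3\ell$. Each of the two intervals of length $r$ adjacent to $I$ contains an interval $J$ of length $3\ell$ with
\[
\int_0^T\!\!\int_J(e/T+\cD)\,dx\,dt\le18\ell d.
\]
Let $\zeta$ be the trapezoid supported in $J$ that equals $1$ on the middle third of $J$. Since $v_t=u_x$,
\[
\Bigl|\int\zeta(v-v_0)\,dx\Bigr|\le\frac1\ell\int_0^T\!\!\int_J|u|\,dx\,dt\le11T\sqrt d=\frac\ell A,\qquad\text{while}\quad\int\zeta v_0\,dx\ge\frac{2\ell}{A}.
\]
So at each time $\max_Jv\ge1/(2A)$. Integrating $\partial_x\sqrt p$ gives
\[
\Pi(t):=1+\sup_Jp\le C+C\ell\int_J\cD\,dx,\qquad\int_0^T\Pi\,dt\le C\ell^2d.
\]
We have $1/v\le\Pi$ on $J$ and $\int_Ju^2\,dx\le Crd$. Therefore
\[
\int_0^T\!\!\int_J|\mathcal Q|\,dx\,dt\le C(rd)^{1/2}\int_0^T\Bigl[\ell^{1/2}\Pi+\Bigl(\Pi\int_J\cD\,dx\Bigr)^{1/2}\Bigr]dt\le C(rd)^{1/2}\ell^{5/2}d.
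\]
Test~\eqref{eq:balance} with the cutoff that equals $1$ between the two intervals $J$, is linear on them, and vanishes elsewhere. The result is
\[
d(r)\le C_0+C_0r^{-1/2}T^{3/2}d(3r)^{9/4}.
\]
For $r\ge CT^3$ it follows that $d(3r)\le2C_0$ implies $d(r)\le2C_0$. Descending from large $r$, we obtain $d(CT^3)\le2C_0$. Thus the energy and the integrated dissipation on each unit interval are at most $CT^3$.

\emph{Step 2: proof of~\eqref{eq:crude}.}
The function $F(v)=\int_1^v\sqrt{P(s)}\,ds/s$ satisfies $|\partial_xF(v)|\le Ce$ and $|F|\le C(1+P)$. Hence $|F(v)|\le CT^3$. Now $|F|$ grows like $v^{1/2}$ at infinity and like $v^{-(\gamma-1)/2}$ at zero, so $v+1/v\le T^C$. The energy then bounds $\Ln{v_x}$, and integration of~\eqref{eq:H1} bounds $\Ln{u_x}$. The bound for $\Delta$ follows by averaging~\eqref{eq:W} over unit intervals.

\emph{Step 3: stability.}
Let $\delta$ denote differences, and normalize all potentials to vanish at $(x,t_0)$. With $Y=\Psi-\nu\log v$, we have
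\[
\delta\Phi_x=\delta v,\qquad\delta\Phi_t=\partial_x(\nu\,\delta\log v+\delta Y),\qquad\delta Y_t=-\delta p.
\]
Multiply the last two equations by $e^{-|x-y|}\delta\Phi$ and $e^{-|x-y|}\delta Y$, and integrate in $y$. We have $\delta v\,\delta\log v\ge T^{-C}(\delta v)^2$ and $|\delta\log v|+|\delta p|\le T^C|\delta v|$. Young's inequality gives
\[
\frac d{dt}\int e^{-|x-y|}\bigl[(\delta\Phi)^2+(\delta Y)^2\bigr]dy\le T^C\int e^{-|x-y|}\bigl[(\delta\Phi)^2+(\delta Y)^2\bigr]dy.
\]
Let $\mathcal I$ be the integral in~\eqref{eq:stability}. The initial value is at most $T^C\mathcal I$, because $\int e^{-|y|}f^2\le4\int e^{-|y|}f'^2$ when $f(0)=0$. On $(x-1,x+1)$, apply the inequality $\|f'\|_\infty\le C\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}$ first to $\delta\Phi$ and then to $\delta\Psi=\delta Y+\nu\,\delta\log v$. Both have $H^2$-norm at most $T^C$ there. This bounds $\delta v$ by $\exp(T^C)\mathcal I^{1/8}$ and $\delta u$ by $\exp(T^C)\mathcal I^{1/32}$, which proves~\eqref{eq:stability} and uniqueness.

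For general $U_0\in\mathcal X_A$, cut the data off outside larger and larger intervals. By~\eqref{eq:stability} the solutions converge locally uniformly. The limit solves~\eqref{eq:NS} and inherits~\eqref{eq:crude}.
\end{proof}

\begin{lem}\label{lem:damping}
Suppose that $|U|\le M\le1/2$ on $(x-2,x+2)\times[t_0,t]$ and that $\|U_x(t_0)\|_{L^2(x-2,x+2)}\le RM$ with $R\ge2$. If $R=2$ or $t-t_0\ge C\log R$, then $\|U_x(t)\|_{L^2(x-1,x+1)}\le CM$.
\end{lem}

\begin{proof}
By~\eqref{eq:w}, $|w(s)|\le M+e^{-(s-t_0)/C}|w(t_0)|$. Hence $\|v_x(s)\|_{L^2(x-2,x+2)}\le CM$ for $s\in I=[\max\{t_0,t-1\},t]$. Testing~\eqref{eq:balance} with a squared cutoff gives $\int_I\int_{x-3/2}^{x+3/2}u_x^2\le CM^2$. Now integrate~\eqref{eq:H1} up to time $t$. Start from $t_0$ if $t-t_0\le1$, and otherwise from a time in $I$ at which the inner integral is at most $CM^2$.
\end{proof}

\begin{lem}\label{lem:gradient}
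Let $U$ be an $H^1(\R)$ solution with $\Hn U\le M\le1/2$ on $[t_0,t]$. Then
\begin{equation}\label{eq:gain}
\Ln{U_x(t)}\le CM(1+t-t_0)^{-1/2}+CM^2\log(1/M),
\end{equation}
and for each $\tau\in(0,1)$,
\begin{equation}\label{eq:short}
\|U(t)\|_\infty\le C\|U(t_0)\|_\infty+C\sqrt\tau\,M+C_\tau M^2\sqrt{t-t_0}.
\end{equation}
\end{lem}

\begin{proof}
Let $G$ be the Green's function of~\eqref{eq:NS} linearized at $U=0$. We use the following result of Liu and Zeng (\cite[Theorem~5.8]{LZ97} and~\cite[Theorem~1.3]{LZ09}; see also~\cite{Koike}). For $k\ge0$, the derivative $\partial_x^kG(\cdot,t)$ is the sum of two parts. One is $e^{-c^2t/\nu}$ times a combination of derivatives of order at most $k$ of the Dirac mass, with coefficients polynomial in $t$. The other is a function bounded by $Ct^{-(k+1)/2}\sum_ie^{-(x-\lambda_it)^2/(Ct)}$.

Let $\varphi_0$ be a mollifier of width $\tau$, and let $\varphi=\varphi_0*\varphi_0$. Then $G(t)$ is a measure with bounded total mass, and $\|\partial_x^kG(t)*\varphi_0\|_{L^1}\le C_\tau(1+t)^{-k/2}$. Also $\|\varphi_0*N\|_\infty\le C_\tau M^2$. Duhamel's formula reads
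\[
U(s)=G(s-t_0)*U(t_0)+\int_{t_0}^s\partial_xG(s-s')*(0,N)^{T}(s')\,ds'.
\]
Convolving with $\varphi$ and using $|U-\varphi*U|\le C\sqrt\tau\,M$ proves~\eqref{eq:short}.

For~\eqref{eq:gain} we may assume $t-t_0\le M^{-2}$. Let $\psi(s)=M(1+s-t_0)^{-1/2}+M^2\log(1/M)$. Duhamel's formula and the momentum equation give
\[
|\varphi*U_x|+|\varphi*U_{xx}|+|\varphi*u_t|\le C_\tau\psi.
\]
Let $X$ and $Y$ be the suprema over $[t_0,t]$ of $\Ln{u_x}/\psi$ and $\Ln{v_x}/\psi$. Put $z=\varphi*u-w$. By~\eqref{eq:w},
\[
\nu v_x/v=z+(u-\varphi*u),\qquad z_t+\frac{\gamma p}{\nu}z=\varphi*u_t-\frac{\gamma p}{\nu}(u-\varphi*u).
\]
Since $\Ln{u-\varphi*u}\le C\tau\Ln{u_x}$, we obtain $Y\le C_\tau+C\tau X$.

Next, sum~\eqref{eq:H1} over integer translates of $\chi$ with exponentially decreasing coefficients. This produces the same inequality with a weight $\varrho$ comparable to $e^{-|x-x_0|}$ on both sides, where $x_0$ is arbitrary. We also have $\int\varrho u_x^2\le C\tau^2\int\varrho u_{xx}^2+C_\tau\psi^2$. For small $\tau$ it follows that
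\[
\frac d{ds}\int\varrho u_x^2\,dx+\int\varrho u_x^2\,dx\le(CY^2+C_\tau)\psi^2.
\]
Hence $X\le CY+C_\tau$. Fixing $\tau$ small enough gives $X+Y\le C$.
\end{proof}

\end{document}
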